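# Picard theorem for transcendental curves in $\mathbb C^2$

Claude

*Autonomous unpublished manuscript*

*AMS subject classification: 32H25, 32Q45, 32Q56. Key words: omitted curve, measure hyperbolicity, Oka manifold, Kähler–Einstein metric.*

> We prove that a nondegenerate entire map of $\mathbb C^2$ can omit a closed complex curve only if the curve has genus zero. No growth condition is imposed on the map or on the curve. More precisely, the complement of every closed curve of positive genus is measure hyperbolic.

## 0. Introduction.

The Picard problem in two variables asks which closed complex curves $A\subset\mathbb C^2$ can be omitted by a holomorphic map $f:\mathbb C^2\to\mathbb C^2$ whose Jacobian $Jf$ is not identically zero. For algebraic curves there is a well developed theory. A complement of logarithmic general type receives no such map, see [C-G], [K-O], [Sa], and the remaining cases are studied in [B-L-1]. The same problem is the first step in deciding which complements of hypersurfaces are Oka manifolds, see [Fo], [Ha].

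This theory needs a compactification and does not apply to a transcendental curve. The examples of transcendental curves that cannot be omitted are usually obtained by making the curve very dense near infinity, see [R-R], [B-F]. We know of no earlier restriction on the Riemann surface underlying an omitted curve. Here we determine which genera can occur.

**Definition 0.1.** *A closed complex curve $A\subset \mathbb C^2$, possibly singular or reducible, has positive genus if its regular part contains two simple loops which meet at exactly one point, transversally. Otherwise it has genus zero.*

Thus genus zero means that the normalization of every component is a plane domain. We write $B_r$ for the ball of radius $r$ about $0\in\mathbb C^2$, and $\Delta$ for the unit disk.

**Definition 0.2.** *A holomorphic map between complex surfaces is nondegenerate if its Jacobian is not identically zero.*

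**Theorem.** *Let $A\subset\mathbb C^2$ be a closed complex curve of positive genus.*

*(a) There is a plurisubharmonic function $u\not\equiv-\infty$ on $\mathbb C^2\setminus A$ such that every holomorphic map $f:B_1\to\mathbb C^2\setminus A$ satisfies*
$$e^{u(f(0))}\,|Jf(0)|^2\le 9 .$$
*Hence the Kobayashi–Eisenman volume form of $\mathbb C^2\setminus A$ is positive outside a pluripolar set.*

*(b) The image of every nondegenerate holomorphic map $\Delta\times\mathbb C\to\mathbb C^2$ meets $A$. In particular no nondegenerate entire map omits $A$.*

**Remarks.** 1. The condition on the genus is sharp. Let $q\not\equiv0$ be an entire function. The curve $\{q(z_1)z_2=1\}$ is isomorphic to $\mathbb C\setminus\{q=0\}$, and it is omitted by
$$(z,t)\mapsto \Big(z,\ \frac{1-e^{tq(z)}}{q(z)}\Big),$$
compare [B-L-1], [Ha]. So an open orientable surface of finite type is homeomorphic to a smooth omitted curve if and only if it is planar. Genus zero does not force a curve to be omitted: [B-F] gives an embedded line with hyperbolic complement.

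2. By (b), a curve of positive genus meets every Fatou–Bieberbach domain. Its complement is never Oka and carries no nonzero complete holomorphic vector field. Nor is the curve the zero section of an embedded tube $A\times\mathbb C\subset\mathbb C^2$.

3. Closedness is essential. By [F-W] the inclusion of a smooth closed curve is a limit of nonproper embeddings which do extend to such tubes.

4. The ambient space matters as well. Nondegenerate maps from $\mathbb C^2$ can omit a smooth cubic in $\mathbb P^2$, and double sections of any genus in $\mathbb C\times\mathbb P^1$, see [B-L-1], [B-L-2].

5. Here is a concrete case. Let $h$ be an entire function of one variable with at least three simple zeros. If $f,g,k$ are entire on $\mathbb C^2$ and $g^2-h(f)=e^k$, then $df\wedge dg\equiv0$.

The function $u$ will be the limit of the Kähler–Einstein potentials of $B_r\setminus A$. Let $A=\{F=0\}$ be irreducible. A handle of $A$ gives a compactly supported 2-form which, after twisting by $F^\kappa$, is closed up to any prescribed power of $\kappa$. In §2 we assume that the potentials tend to $-\infty$ and correct this form to a holomorphic one, with $\kappa$ tied to the rate of divergence. In §3 two such forms give a lower bound for the potentials which contradicts that rate.

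For algebraic curves the twist by $F^\kappa$ is familiar from the theory of cyclic coverings, see [Es]. Our use of the gradient term in Hörmander's inequality is close to the estimates of [L-R-Y].

**Table of contents**

0. Introduction.
1. Kähler–Einstein and Poincaré metrics.
2. Holomorphic functions produced by a handle.
3. Level curves near the handle.
4. Open questions.

References.

## 1. Kähler–Einstein and Poincaré metrics.

We begin with the three facts about canonical metrics that will be used. Write $Hv=(v_{j\bar k})$ for the complex Hessian. When $v$ is only plurisubharmonic (psh), $Hv$ means the density of the absolutely continuous part. Integrals are taken with respect to Lebesgue measure.

**Theorem 1.1.** *(Cheng–Yau, Mok–Yau). Every bounded pseudoconvex domain $W\subset\mathbb C^2$ carries a smooth strictly psh function $u_W$ with $\det Hu_W=e^{u_W}$, and these functions have the following properties.*

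*(1) If $W$ is smoothly bounded and strictly pseudoconvex, then $u_W\to+\infty$ at $\partial W$.*

*(2) If $W'\subset W$, then $u_{W'}\ge u_W$ on $W'$. If smooth strictly pseudoconvex domains $D_j\Subset W$ increase to $W$, then $u_{D_j}\to u_W$ locally uniformly.*

*(3) Every holomorphic $f:B_1\to W$ satisfies $e^{u_W(f(0))}|Jf(0)|^2\le9$.*

See [C-Y] and [M-Y]. Part (3) is the Schwarz lemma for volume forms, since $e^{u_{B_1}}=9(1-|z|^2)^{-3}$.

**Lemma 1.2.** *Let $D$ be a bounded smooth strictly pseudoconvex domain, let $v$ be psh near $\bar D$, and put $\Omega=\{u_D\le v\}$. Then*
$$\int_\Omega\det Hv\le\int_\Omega e^{u_D}<\infty .$$

*Proof.* Let $v_n$ be the standard regularization of $v$ at scale $1/n$, plus $1/n$. The sets $\Omega_n=\{u_D<v_n\}$ are relatively compact in $D$ and decrease to $\Omega$. The comparison principle for smooth psh functions gives
$$\int_\Omega\det Hv_n\le\int_{\Omega_n}\det Hv_n\le\int_{\Omega_n}e^{u_D}.$$
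Since $Hv_n\to Hv$ almost everywhere, Fatou's lemma applies. q.e.d.

**Theorem 1.3.** *(Il'yashenko, Yamaguchi, Kizuka). Let $Z$ be a holomorphic vector field without zeros on a connected Stein manifold. Put on each leaf its Poincaré metric of curvature $-1$, or the zero metric if the leaf is not hyperbolic. Then $\Lambda=\log\|Z\|^2$ is psh or identically $-\infty$.*

This combines Theorems 2.1 and 2.3 of [Br]. In the time $s$ of $Z$ the curvature equation reads $\Lambda_{s\bar s}=\frac12e^\Lambda$. Therefore, if $\Lambda\not\equiv-\infty$,
$$\sum\Lambda_{j\bar k}Z_j\bar Z_k=\tfrac12e^\Lambda\quad\text{almost everywhere.}\tag{1.1}$$

## 2. Holomorphic functions produced by a handle.

Replacing $A$ by one of its components, we assume that it is irreducible. Let $F$ be an entire function generating its ideal. Put
$$U=\mathbb C^2\setminus A,\qquad U_r=B_r\setminus A,\qquad u_r=u_{U_r},\qquad \varphi_r=u_r+\log|F|^2 .$$
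Near a regular point of $A$ take coordinates $(x,t)$ with $t=F$. Theorem 1.1(3), applied to the maps $\zeta\mapsto(x+c\zeta_1,te^{\zeta_2})$ with a small fixed $c$, shows that $\varphi_r$ is locally bounded above there. So $\varphi_r$ extends as a psh function across $A_{\rm reg}$, and then across the isolated singular points.

The functions $\varphi_r$ decrease with $r$. Our aim is to show that their limit is not identically $-\infty$. Until the last step of §3 we suppose the contrary:
$$\varphi_r\to-\infty\quad\text{locally uniformly on }\mathbb C^2.\tag{2.1}$$
Put
$$L_r=-\sup_{\bar B_1}\varphi_r,\qquad m=\lfloor e^{L_r/3}\rfloor,\qquad \varepsilon=m^{-8},\qquad \varphi=\varphi_r,\qquad E=e^{-\varepsilon\varphi}.$$
We let $r\to\infty$ along a sequence, and $o(1)$ refers to this limit. The positive constants $C,c$ do not depend on $r$. On any fixed compact set, $\varphi\le0$ and $E\ge1$ for large $r$.

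The first lemma says that the rate of divergence is the same on all compact sets.

**Lemma 2.1.** *One has $\varphi/\log m\to-3$ in $L^1_{\rm loc}(\mathbb C^2)$. On every compact set $e^{\varphi}\le m^{-3+o(1)}$.*

*Proof.* The functions $\varphi_r/L_r$ are eventually negative on each ball, and their supremum on $\bar B_1$ is $-1$. Hence they are relatively compact in $L^1_{\rm loc}$. Any limit is a psh function on $\mathbb C^2$ bounded above, so it is a constant. By the Hartogs lemma this constant is $-1$. The same lemma gives the upper bound. Finally, $L_r=(3+o(1))\log m$. q.e.d.

In the rest of this section $\kappa$ is either $1/m$ or $2/m$, and $w=|F|^{2\kappa-2}$.

**Lemma 2.2.** *Let $K$ be a compact set disjoint from ${\rm Sing}\,A$. Then*
$$\int_Kw(E-1)^2\le\varepsilon^2m^{3+o(1)},\qquad\int_KwE\le Cm,\qquad\int_{K\cap\{|F|>1/m\}}w\le C\log m.\tag{2.2}$$
*If $\Phi$ is supported in $K$ and bounded in $C^1$ independently of $r$, then*
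$$\kappa\int\Phi w=\pi\int_A\Phi\,|\partial F|^{-2}+o(1),\tag{2.3}$$
*where $|\partial F|^2=|F_{z_1}|^2+|F_{z_2}|^2$ and $A$ carries Euclidean area.*

*Proof.* Using $F$ as a coordinate near $K\cap A$, we get (2.3), the last inequality in (2.2), and $\int_Kw\le Cm$. In the same way $\int_Kw^p\le Cm$ for $p=1+\frac1{2m}$, because $(2-2\kappa)p\le2-\frac1m$. The conjugate exponent is $p'=2m+1$.

Put $X=|\varphi|/\log m$. By Lemma 2.1 and the uniform exponential integrability of psh functions ([Hö-2], Proposition 4.4.5), $\int_Ke^{cX}\le C$ for some $c>0$. For large $r$,
$$(E-1)^2\le(\varepsilon\log m)^2X^2e^{2\varepsilon X\log m}\le C(\varepsilon p'\log m)^2e^{cX/p'}.$$
Hölder's inequality gives the first bound in (2.2). The second follows from it by the Cauchy–Schwarz inequality. q.e.d.

The topology of $U$ enters through the next lemma. Let $\alpha_1,\alpha_2$ be real closed 1-forms with compact support in $A_{\rm reg}$, dual to the two loops of Definition 0.1. For a suitable sign, $\alpha=\alpha_1\pm i\alpha_2$ satisfies $i\int_A\alpha\wedge\bar\alpha>0$. This means that
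$$I_1:=\int_A|\alpha^{1,0}|^2\;>\;I_2:=\int_A|\alpha^{0,1}|^2.\tag{2.4}$$
Pull $\alpha$ back by the nearest point projection to a thin tube around $A_{\rm reg}$, and cut it off in the normal direction. The result is a smooth 1-form $a$ with compact support in $\mathbb C^2\setminus{\rm Sing}\,A$. It is closed near $A$, and at points of $A$ it vanishes on vectors orthogonal to $A$.

**Lemma 2.3.** *There are smooth 2-forms $\sigma=\sigma_\kappa$ on $\mathbb C^2$, bounded in $C^1$ and supported in a fixed compact set $K\subset\mathbb C^2\setminus{\rm Sing}\,A$, such that $\sigma=a\wedge dF$ in a fixed neighborhood of $A$ and*
$$d\sigma+(\kappa-1)\frac{dF}F\wedge\sigma=\tau,\qquad|\tau|\le C\kappa^7.\tag{2.5}$$

*Proof.* Put $\eta=dF/F$. Since $A_{\rm reg}$ is connected and $\mathbb C^2\setminus{\rm Sing}\,A$ is simply connected, the Gysin sequence shows that $\eta$ spans $H^1(U,\mathbb C)$. By Poincaré duality, a closed 3-form $\xi$ with compact support in $U$ has a compactly supported primitive in $U$ as soon as $\int\xi\wedge\eta=0$. This condition holds whenever $\xi$ is divisible by $\eta$.

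Choose a 2-form $e$ with compact support in $U$ and $de=-da\wedge\eta$. The form $s_0=a\wedge\eta+e$ is closed on $U$, and $\eta\wedge s_0=\eta\wedge e$ has compact support in $U$. Now choose successively $s_1,\dots,s_6$ with compact support in $U$ and
$$ds_j=-\eta\wedge s_{j-1}.$$
This is possible because the right side is closed and divisible by $\eta$. The sum $s=\sum_{j=0}^6\kappa^js_j$ satisfies $ds+\kappa\eta\wedge s=\kappa^7\eta\wedge s_6$. Take $\sigma=Fs$. q.e.d.

**Proposition 2.4.** *For large $r$ there is a holomorphic function $h$ on $B_r$ with*
$$\int_{B_r}|h|^2wE\le Cm.\tag{2.6}$$
*On every fixed compact set, $|h|+|dh|\le C\sqrt m$. After passing to a subsequence, the restrictions of $h$ to $A_{\rm reg}$ converge locally uniformly to a function which is not identically zero.*

*Proof.* Write the parts of $\sigma$ of types $(2,0)$ and $(1,1)$ as
$$S\,dz_1\wedge dz_2,\qquad\sum_k(b_{1k}\,dz_2-b_{2k}\,dz_1)\wedge d\bar z_k .$$
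At a point of $A_{\rm reg}$ take unitary coordinates with one axis tangent to $A$. There $|S|=|\alpha^{1,0}||\partial F|$ and $|b|=|\alpha^{0,1}||\partial F|$, where $|b|^2=\sum|b_{jk}|^2$. By (2.3),
$$\kappa\int|S|^2w\to\pi I_1,\qquad\kappa\int|b|^2w\to\pi I_2.\tag{2.7}$$
We shall show that the distance from $S$ to the holomorphic functions is essentially at most the norm of $b$.

*Step 1. The orthogonal projection.* Fix a large $r$, and let $\delta>0$ be small depending on $r$. Let $\varphi_\delta\ge\varphi$ be the standard regularization of $\varphi$ at scale $\delta$. On the closure of $B_{r-2\delta}$ put
$$w_\delta=(|F|^2+\delta)^{\kappa-1},\qquad E_\delta=e^{-\varepsilon\varphi_\delta},\qquad e^{-\psi}=w_\delta E_\delta .$$
Then $\psi$ is smooth and psh, $w_\delta\le w$ and $E_\delta\le E$. Denote by $\|\cdot\|$ the norm of $L^2(B_{r-2\delta},e^{-\psi})$.

Write $S=h_\delta+y$, with $h_\delta$ holomorphic and $y$ orthogonal to all holomorphic functions in this space. Then $y=\bar\partial^*\gamma$ for a $\bar\partial$-closed form $\gamma=\sum\gamma_kd\bar z_k$, smooth in the open ball. Hörmander's basic inequality ([Hö-1], §2.1) gives
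$$\int\Big(\sum_{j,k}\Big|\frac{\partial\gamma_k}{\partial\bar z_j}\Big|^2+\varepsilon\sum_{j,k}(\varphi_\delta)_{j\bar k}\gamma_j\bar\gamma_k\Big)e^{-\psi}\le\|y\|^2.\tag{2.8}$$

*Step 2. A bound for $\gamma$ on $K$.* We claim that
$$\Big(\int_K|\gamma|^2e^{-\psi}\Big)^{1/2}\le m^{6+o(1)}\|y\|.\tag{2.9}$$
Fix $\rho\ge1$ with $K\subset B_\rho$. On $B_{2\rho}$ we have $\varphi_\delta\le0$ and $e^{-\psi}\ge c$. On $B_{3\rho}\setminus A$ we have $\det H\varphi=e^{u_r}\ge ce^{\varphi}$. By the concavity of $\det^{1/2}$ and Jensen's inequality, $\det H\varphi_\delta\ge ce^{\varphi_\delta}$ on $B_{2\rho}$. So the least eigenvalue of $H\varphi_\delta$ is at least $ce^{\varphi_\delta}/{\rm tr}\,H\varphi_\delta$. Moreover, by Lemma 2.1,
$$\int_{B_{2\rho}}{\rm tr}\,H\varphi_\delta\le C\int_{B_{3\rho}}|\varphi|\le C\log m .$$
Now (2.8) and the Cauchy–Schwarz inequality yield
$$\int_{B_{2\rho}}|\gamma|e^{\varphi_\delta/2}\le C\varepsilon^{-1/2}(\log m)^{1/2}\|y\|=m^{4+o(1)}\|y\|.\tag{2.10}$$

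By Hörmander's existence theorem on $B_{2\rho}$ and (2.8), there are functions $\gamma_k'$ with $\bar\partial\gamma'_k=\bar\partial\gamma_k$ and
$$\int_{B_{2\rho}}|\gamma'|^2e^{-\psi}\le C\|y\|^2 .$$
Here $C$ depends only on $\rho$. The vector function $g=\gamma-\gamma'$ is holomorphic, and it also satisfies (2.10). For $z\in K$ denote by $\mathcal M$ the mean over the ball of radius $\rho$ about $z$. Then
$$\log|g(z)|\le\mathcal M(\log|g|)\le\log\mathcal M\big(|g|e^{\varphi_\delta/2}\big)-\tfrac12\mathcal M(\varphi).$$
By Lemma 2.1 the last term equals $(\frac32+o(1))\log m$, uniformly in $z$. Hence $\sup_K|g|\le m^{11/2+o(1)}\|y\|$. Since $\int_Ke^{-\psi}\le Cm$ by (2.2), the claim follows.

*Step 3. A bound for $y$.* The part of type $(2,1)$ of (2.5) is
$$\frac{\partial S}{\partial\bar z_k}+\sum_j\Big(\frac{\partial b_{jk}}{\partial z_j}+(\kappa-1)\frac{F_{z_j}}Fb_{jk}\Big)=\tau_k,$$
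where $\tau_k$ is the corresponding coefficient of $\tau$. The sums $\sum_jF_{z_j}b_{jk}$ vanish near $A$, because $dF\wedge\sigma=0$ there. Therefore
$$\tau_k^\delta:=\frac{\partial S}{\partial\bar z_k}+\frac1{w_\delta}\sum_j\frac{\partial(w_\delta b_{jk})}{\partial z_j}$$
tends uniformly to $\tau_k$ as $\delta\to0$. For small $\delta$ we thus have $|\tau^\delta|\le Cm^{-7}$.

In the identity $\|y\|^2=\langle S,y\rangle=\langle\bar\partial S,\gamma\rangle$ write $e^{-\psi}=w_\delta+w_\delta(E_\delta-1)$, and integrate by parts in the first summand. We obtain
$$\|y\|^2=\sum_{j,k}\int_Kb_{jk}\,\overline{\frac{\partial\gamma_k}{\partial\bar z_j}}\,w_\delta+\sum_k\int_K\tau_k^\delta\bar\gamma_kw_\delta+\sum_k\int_K\frac{\partial S}{\partial\bar z_k}\bar\gamma_k\,w_\delta(E_\delta-1).$$
On $K$ we have $1\le E_\delta\le E$, and so $w_\delta\le e^{-\psi}$. By (2.8) the first term is at most $(\int|b|^2w)^{1/2}\|y\|$ in absolute value. By (2.2) and (2.9) the other two are together at most
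$$\big(Cm^{-7}m^{1/2}+\varepsilon m^{3/2+o(1)}\big)\,m^{6+o(1)}\|y\|=m^{-1/2+o(1)}\|y\|.$$
Thus $\|y\|\le(\int|b|^2w)^{1/2}+o(1)$.

Let $\delta\to0$ with $r$ fixed. By Montel's theorem a subsequence of the $h_\delta$ converges to some $h\in\mathcal O(B_r)$. Fatou's lemma and (2.7) give
$$\kappa\int_{B_r}|S-h|^2wE\le\pi I_2+o(1).\tag{2.11}$$
Together with (2.2) this proves (2.6). Since $wE\ge c$ on fixed compact sets, the bounds for $h$ and $dh$ follow.

*Step 4. The restriction to $A$.* In local coordinates $(x,t)$ with $t=F$, the mean value inequality on the circles $|t|={\rm const}$ gives
$$\int|h(x,0)|^2\le C\kappa\int|h|^2w\le C .$$
So the restrictions to $A_{\rm reg}$ form a normal family, and we pass to a convergent subsequence.

Suppose that the limit is zero. Since $|dh|\le C\sqrt m$, it follows that $h\to0$ uniformly on $K'=K\cap\{|F|\le1/m\}$. By (2.2) and (2.7),
$$\kappa\int_{K'}|S-h|^2w\to\pi I_1 .$$
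As $E\ge1$ on $K$, this contradicts (2.11) and (2.4). q.e.d.

## 3. Level curves near the handle.

We keep the assumption (2.1) and derive a contradiction. Let $h_1$ and $h_2$ be given by Proposition 2.4 for $\kappa=1/m$ and $\kappa=2/m$, along a common subsequence. Put
$$M=F\Big(\frac{h_2}{h_1}\Big)^m,\qquad P=|h_1|^2|F|^{2/m-2}+|h_2|^2|F|^{4/m-2}.$$
Then $M$ is meromorphic on $B_r$, and
$$P=|h_1|^2|F|^{2/m-2}\big(1+|M|^{2/m}\big),\qquad\int_{B_r}PE\le Cm.\tag{3.1}$$

The limits of $h_1$ and $h_2$ on the connected curve $A_{\rm reg}$ have discrete zeros. So has $F_{z_2}$, because $A$ is not a line. Move the two loops off these zeros. Let $R\Subset A_{\rm reg}$ be a connected neighborhood of their union whose closure also avoids the zeros.

The flow of $F_{z_2}^{-1}\partial/\partial z_2$ identifies a fixed tube around $R$ with the product of $R$ and a disk. We write its points as $(x,t)$, where $t=F$. For large $r$ the functions $|h_i(x,0)|$ are bounded above and below on $R$. Fix $C_0$ with $C_0^{-1}\le|h_2/h_1|\le C_0$ on $R$, and put
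$$\mathcal A=\{\mu\in\mathbb C:(8C_0)^{-m}<|\mu|<(4C_0)^{-m}\}.$$

**Lemma 3.1.** *For large $r$ and every $\mu\in\mathcal A$, the set*
$$\Gamma_\mu=\{(x,t):x\in R,\ |t|<2^{-m},\ M(x,t)=\mu\}$$
*is a holomorphic graph over $R$. The union $\Sigma$ of these graphs is relatively compact in $U_r$, and*
$$P\ge c|F|^{-2}\ \text{ on }\Sigma,\qquad\int_\Sigma|F|^{-2}\le Cm.\tag{3.2}$$

*Proof.* Put $q=h_2/h_1$. For $|t|\le2^{-m}$ the bound $|dh_i|\le C\sqrt m$ gives
$$q(x,t)^m=q(x,0)^m\big(1+O(m^{3/2}2^{-m})\big).$$
So the equation $M=\mu$ reads $t(1+o(1))=\mu\,q(x,0)^{-m}$. The modulus of the right side lies between $(8C_0^2)^{-m}$ and $4^{-m}$. By Rouché's theorem there is exactly one root in $|t|<2^{-m}$, and it is simple. It satisfies $|t|\ge C^{-m}$. In particular $|F|^{2/m}\ge c$ on $\Sigma$, and both inequalities follow. q.e.d.

By Theorem 1.1(2) we can choose a smooth strictly pseudoconvex domain $D$ with
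$$\Sigma\Subset D\Subset U_r,\qquad u_D\le u_r+1\ \text{ on }\Sigma .\tag{3.3}$$
Take $r'<r$ with $D\Subset B_{r'}$. Consider the holomorphic form and vector field
$$\omega=Fh_1h_2\frac{dM}M=h_1h_2\,dF+mF(h_1dh_2-h_2dh_1)=\omega_1dz_1+\omega_2dz_2,$$
$$Z=\omega_2\frac\partial{\partial z_1}-\omega_1\frac\partial{\partial z_2}.$$
We have $ZM=0$, and $Zh_i$ is divisible by $h_i$.

Only finitely many irreducible components of $\{\omega=0\}$ meet $\bar B_{r'}$. Hence $M$ has finitely many critical values on $U_{r'}\setminus\{h_1h_2=0\}$. Remove from $U_{r'}$ the curve $\{h_1h_2=0\}$ and the level sets of these critical values. What remains is a Stein domain $W$ on which $Z$ has no zeros. Let $\Lambda$ be the function given by Theorem 1.3 on $W$.

All but finitely many $\Gamma_\mu$ lie in leaves of $W$. These leaves are noncompact and of positive genus, hence hyperbolic. So $\Lambda\not\equiv-\infty$. The removed curve is invariant under $Z$. Near any of its points, therefore, orbits starting in $W$ remain in $W$ for a uniform complex time. By the Schwarz lemma $\Lambda$ is locally bounded above there, and it extends to a psh function on $U_{r'}$.

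Put
$$Q=m^{-2}|F|^{6/m-6}P^{-2},\qquad\nu=Qe^\Lambda .$$
From (3.1) we get, on $W$,
$$(\log P)_{j\bar k}=\frac{|M|^{2/m}}{m^2(1+|M|^{2/m})^2}\,\frac{M_{z_j}\overline{M_{z_k}}}{|M|^2}=Q\,\omega_j\bar\omega_k.\tag{3.4}$$

**Lemma 3.2.** $\displaystyle\int_\Sigma\nu\ge\frac cm$.

*Proof.* If $s$ is the local time of $Z$, then $dz_1\wedge dz_2=ds\wedge\omega$. In view of (3.4),
$$\int_\Sigma\nu=\int_{\mathcal A}{\rm area}(\Gamma_\mu)\,\frac{|\mu|^{2/m}}{m^2(1+|\mu|^{2/m})^2\,|\mu|^2},$$
where the area is measured in the Poincaré metric of the leaf containing $\Gamma_\mu$. On $\mathcal A$ the quantity $|\mu|^{2/m}$ is bounded above and below, and $\int_{\mathcal A}|\mu|^{-2}=2\pi m\log2$. It remains to prove that ${\rm area}(\Gamma_\mu)\ge c$.

Fix annular neighborhoods of the two loops in $R$. Their copies in $\Gamma_\mu$ have fixed moduli, and their cores have intersection number $\pm1$. These cores are therefore homotopic in the leaf to two closed geodesics which cross. By the collar lemma, one of the geodesics is longer than a universal constant. The same then holds for every core curve of the corresponding annulus. The length–area inequality on this annulus gives the required bound. q.e.d.

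**Lemma 3.3.** $\displaystyle\int_\Sigma\nu\le m^{-2+o(1)}$.

*Proof.* Define $v$ on $U_{r'}$ by
$$e^{(4+3\varepsilon)v}=m^{-9}\,\nu P^3|F|^{-6\varepsilon}.\tag{3.5}$$
Up to a pluriharmonic function, $(4+3\varepsilon)v$ equals $\Lambda+\log P$. So $v$ is psh on $U_{r'}$. For any Hermitian $2\times2$ matrix $(a_{j\bar k})$,
$$\det(a_{j\bar k}+Q\omega_j\bar\omega_k)=\det(a_{j\bar k})+Q\sum a_{j\bar k}Z_j\bar Z_k .$$
By (3.4) and (1.1) it follows that, almost everywhere,
$$\det Hv\ge\frac{\nu}{2(4+3\varepsilon)^2}\ge\frac\nu{50}.$$

Let $\Omega=\{u_D\le v\}\subset D$. Since $u_D\ge u_r$, formula (3.5) gives on $\Omega$
$$e^{4u_D}\le m^{-9}\nu\,\big(P|F|^{-2\varepsilon}e^{-\varepsilon u_D}\big)^3\le m^{-9}\nu\,(PE)^3 .$$
By Lemma 1.2 the integral $\int_\Omega\nu$ is finite. The same lemma, Hölder's inequality and (3.1) yield
$$\frac1{50}\int_\Omega\nu\le\int_\Omega e^{u_D}\le m^{-9/4}\Big(\int_\Omega\nu\Big)^{1/4}(Cm)^{3/4}.$$
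Hence $\int_\Omega\nu\le Cm^{-2}$.

On $\Sigma\setminus\Omega$ we have $v<u_D\le\varphi-\log|F|^2+1$, by (3.3). The set $\Sigma$ lies in a fixed compact set. So (3.5), (3.2) and Lemma 2.1 give there
$$\nu\le Cm^9e^{4\varphi}|F|^{-8}P^{-3}\le m^{-3+o(1)}|F|^{-2}.$$
By (3.2) again, $\int_{\Sigma\setminus\Omega}\nu\le m^{-2+o(1)}$. q.e.d.

*End of the proof of the Theorem.* Lemmas 3.2 and 3.3 are incompatible for large $r$. So (2.1) is false, and the decreasing limit $u=\lim u_r$ is a psh function on $U$, not identically $-\infty$.

Let $f:B_1\to U$ be holomorphic and let $0<\lambda<1$. The map $\zeta\mapsto f(\lambda\zeta)$ takes values in some $U_r$. By Theorem 1.1(3), $\lambda^4e^{u(f(0))}|Jf(0)|^2\le9$. Letting $\lambda\to1$ we obtain part (a).

Now let $f:\Delta\times\mathbb C\to U$ be holomorphic and let $z\in\Delta\times\mathbb C$. Apply (a) to
$$\zeta\mapsto f\big(z_1+(1-|z_1|)\zeta_1,\ z_2+N\zeta_2\big)$$
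and let $N\to\infty$. We get $e^{u(f(z))}|Jf(z)|^2=0$. If $f$ were nondegenerate, $u$ would equal $-\infty$ on an open set, which is impossible. This proves part (b). q.e.d.

## 4. Open questions.

The Theorem does not decide which curves of genus zero are omitted. By Remark 1 the answer depends on the embedding, but one can still ask about the conformal type.

*Question 1. Which plane domains admit a proper holomorphic embedding into $\mathbb C^2$ whose image is omitted by a nondegenerate entire map?*

The forms $F^{\kappa-1}h\,dz_1\wedge dz_2$ of §2 have poles of order less than one along $A$. This suggests a version with ramification, like the one proved for algebraic divisors in [Sa].

*Conjecture 2. For every closed curve $A\subset\mathbb C^2$ of positive genus there is an integer $k$ with the following property. For every nondegenerate entire map $f$, the divisor $f^*A$ has a component of multiplicity less than $k$.*

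In $\mathbb C^n$ the obstructions in Lemma 2.3 lie in $H_{n-1}(\mathbb C^n\setminus A)$. For $n\ge3$ our argument for their vanishing no longer applies.

*Question 3. Can a nondegenerate entire map of $\mathbb C^n$, $n\ge3$, omit a closed hypersurface biholomorphic to a Zariski open subset of a projective manifold of general type?*
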